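# Sharp volume comparison for Funk and Hilbert geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Faifman's conjecture that ellipsoids maximize the Holmes–Thompson volume of centered Funk balls, in every dimension, at every radius, and without symmetry assumptions. For the same projectively invariant measure we prove a sharp Bishop inequality: every ball in every Hilbert geometry has at most the volume of a hyperbolic ball of the same radius, with equality only for ellipsoids. For centrally symmetric bodies we also prove the sharp lower bound conjectured by Faifman, Vernicos and Walsh, and we extend Ball's Santaló-type inequality to all moments.

## 1. Introduction

Let $K\subset\mathbb R^n$ be a convex body with $0$ in its interior. Write $\|x\|_K$ for its gauge, which need not be even, $K^\circ$ for its polar, and $|K|$ for its volume. Let $B$ be the Euclidean unit ball, and put
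$$\omega_n=|B|,\qquad P(K)=|K||K^\circ|/\omega_n^2 .$$
We call $K$ *centered* if its centroid is $0$. The Blaschke–Santaló inequality says that $P(K)\le1$ if $K$ or $K^\circ$ is centered, with equality only for ellipsoids [MP].

For distinct interior points $x,y$, let $y'$ be the point where the ray from $x$ through $y$ meets $\partial K$. The Funk and Hilbert distances are
$$d_F(x,y)=\log\frac{|x-y'|}{|y-y'|},\qquad d_H(x,y)=\frac{d_F(x,y)+d_F(y,x)}2 .$$
The forward Funk ball of radius $R$ about $0$ is $\lambda K$, where $\lambda=1-e^{-R}$. The Holmes–Thompson measure of the Funk metric is
$$\mu_K(U)=\frac1{\omega_n}\int_U|(K-x)^\circ|\,dx=\frac1{\omega_n}\int_U\int_{K^\circ}\frac{dy\,dx}{(1-x\cdot y)^{n+1}}.\tag{1}$$
It is projectively invariant [Fa], so it is also a natural measure for Hilbert geometry. For $K=B$ it is the hyperbolic volume of the Klein model.

### Previous results

Ohta [Oh] proved curvature-dimension bounds, and hence Bishop–Gromov comparison, for both geometries with Lebesgue measure. He noted that the bounds are far from optimal even for the Klein model, and suggested looking for a measure adapted to the domain.

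Sharp upper bounds for general Hilbert geometries were known asymptotically. Tholozan [Th] and Vernicos–Walsh [VW] proved that the volume entropy is at most $n-1$. Vernicos–Yang [VY] proved that ellipsoids maximize the centro-projective area, which governs the volume of large balls in smooth domains [BBV].

Faifman [Fa] conjectured that ellipsoids maximize $\mu_K(\lambda K)$ among centered bodies, for every $\lambda$. The limits $\lambda\to0$ and $\lambda\to1$ are the Blaschke–Santaló and centro-affine isoperimetric inequalities. He proved the conjecture for unconditional bodies, together with sharp bounds for the moments $\int_{K\times K^\circ}(x\cdot y)^{2j}$. For general symmetric bodies, the case $j=1$ was Ball's conjecture, recently proved by Böröczky, Patsalos and Saroglou [BPS].

Faifman, Vernicos and Walsh [FVW] conjectured that Hanner polytopes minimize $\mu_K(\lambda K)$ among symmetric bodies, and proved this for unconditional bodies. Here the two limits are the symmetric Mahler conjecture, proved by OpenAI [OA], and Kalai's flag conjecture, which Winter [Wi] deduced from Mahler's.

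### New results

**Theorem 1 (Faifman's conjecture).** *If $K$ or $K^\circ$ is centered, then for every $0<\lambda<1$,*
$$\mu_K(\lambda K)\le\sqrt{P(K)}\;\mu_B(\lambda B).$$
*In particular $\mu_K(\lambda K)\le\mu_B(\lambda B)$, with equality if and only if $K$ is an ellipsoid.*

**Theorem 2 (Bishop inequality for Hilbert geometry).** *For every convex body $K$, every interior point $p$ and every $R>0$,*
$$\mu_K\{x:d_H(p,x)\le R\}\le n\omega_n\int_0^R\sinh^{n-1}t\,dt .$$
*Equality holds if and only if $K$ is an ellipsoid.*

**Theorem 3 (the symmetric Faifman–Vernicos–Walsh conjecture).** *If $K=-K$, then for every $0<\lambda<1$,*
$$\mu_K(\lambda K)\ge\frac{2^n}{n!\,\omega_n}\Big(\log\frac{1+\lambda}{1-\lambda}\Big)^n .$$

Hanner polytopes attain this value [FVW].

**Theorem 4 (all moments).** *If $K=-K$, then for every real $p>0$,*
$$\int_{K\times K^\circ}|x\cdot y|^p\,dx\,dy\le\sqrt{P(K)}\int_{B\times B}|x\cdot y|^p\,dx\,dy .$$

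### Methods and credit

For Theorems 1 and 2 we bound a Laplace transform by Fourier transforms along random analytic discs. The poles of the discs are placed in electrostatic equilibrium, and the entropy power inequality then gives the sharp constant.

Plancherel's theorem was used for the symmetric Blaschke–Santaló inequality by Bianchi and Kelly [BK], and our proof of Theorem 4 extends their idea. Entropy formulations of Santaló inequalities appear in Fathi [Ft], and Courtade and Wang [CW] used independent copies to remove symmetry assumptions.

Theorem 3 adapts the method of [OA], which builds on Gross's conformal Skorokhod embedding [Gr]. Our contribution there is a planar domain whose harmonic measure matches the Funk metric.

## 2. An entropy inequality from analytic discs

Call a random vector in $\mathbb R^n$ *admissible* if it has a bounded density and a finite second moment. Its differential entropy $h$ is then finite. We use two standard facts [DCT]. The first is Gibbs' inequality: for bounded integrable $g\ge0$,
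$$h(X)+\mathbb E\log g(X)\le\log\int g .\tag{2}$$
The second is the entropy power inequality in linear form: for independent admissible $X_j$ and a nonzero real vector $\beta=(\beta_j)$,
$$h\Big(\sum_j\beta_jX_j\Big)\ge n\log|\beta|+\sum_j\frac{\beta_j^2}{|\beta|^2}\,h(X_j).\tag{3}$$

Put $\varphi(x)=\frac12\|x\|_K^2$ and $\psi(y)=\frac12\|y\|_{K^\circ}^2$. Since $x\cdot y\le\|x\|_K\|y\|_{K^\circ}$, we have
$$D(x,y):=\varphi(x)+\psi(y)-x\cdot y\ge0 .$$
Fix $s>0$ and define
$$F(x)=\int e^{x\cdot y-(1+s)\psi(y)}dy,\qquad Z=\int e^{-2s\varphi},\qquad Z'=\int e^{-2s\psi}.$$
The function $\log F$ is convex and grows at most quadratically. Polar coordinates give $ZZ'=(\pi/s)^nP(K)$.

Let $\mathbb D$ be the unit disc, and let $\int_{\mathbb T}$ denote the average over the unit circle $\mathbb T$. Take $m\ge1$, weights $a_0,\dots,a_m>0$ with sum $1$, and distinct *nodes* $\zeta_j=e^{i\theta_j}$. Set
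$$A_j(z)=a_j\frac{\zeta_j+z}{\zeta_j-z}.$$
Then $A_j(0)=a_j$ and $\operatorname{Re}A_j>0$ in $\mathbb D$. On $\mathbb T$ we have $A_j=i\beta_j$, where
$$\beta_j(e^{i\theta})=a_j\cot\frac{\theta-\theta_j}2 .$$

**Lemma 5.** *Let $X_0,\dots,X_m$ be random vectors with finite second moments, not necessarily independent. Suppose that for almost every $z\in\mathbb T$ the vector $S_z=\sum_j\beta_j(z)X_j$ is admissible and $h(S_z)\ge H(z)$, where $H$ is integrable. Then*
$$2\,\mathbb E\log F\Big(\sum_ja_jX_j\Big)-2\sum_ja_j\,\mathbb E\varphi(X_j)+\int_{\mathbb T}H\le n\log2\pi+\log Z'.$$

*Proof.* For fixed $x_0,\dots,x_m$ define
$$G(z)=\int\exp\Big(-s\psi(y)-\sum_jA_j(z)D(x_j,y)\Big)dy .$$
Since $D\ge0$, the integrand is bounded in modulus by $e^{-s\psi}$. Thus $G$ is holomorphic in $\mathbb D$, continuous up to $\mathbb T$ away from the nodes, and bounded independently of the $x_j$. Subharmonicity and Fatou's lemma give
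$$2\log F\Big(\sum_ja_jx_j\Big)-2\sum_ja_j\varphi(x_j)=\log|G(0)|^2\le\int_{\mathbb T}\log|G|^2 .\tag{4}$$
If $z\in\mathbb T$ is not a node, then $|G(z)|=|\Phi_z(\sum_j\beta_j(z)x_j)|$, where
$$\Phi_z(\xi)=\int e^{i\xi\cdot y}\exp\Big(-\big(s+i\textstyle\sum_j\beta_j(z)\big)\psi(y)\Big)dy .$$
By Plancherel's theorem, $\int|\Phi_z|^2=(2\pi)^nZ'$. Hence (2) gives
$$\mathbb E\log|\Phi_z(S_z)|^2\le n\log2\pi+\log Z'-H(z).$$
Put $x_j=X_j$ in (4) and take expectations. The expectation and the circle average can be exchanged because $\log|G|$ is uniformly bounded above. ∎

For suitable nodes, the average of the right side of (3) can be computed exactly.

**Lemma 6.** *Let $\sigma=(1-\sum_ja_j^2)^{1/2}$. The nodes can be chosen so that*
$$\int_{\mathbb T}\log|\beta|=\log(1+\sigma),\qquad w_j:=\int_{\mathbb T}\frac{\beta_j^2}{|\beta|^2}=\frac{a_j}{\sigma}\Big(1-\frac{a_j}{1+\sigma}\Big).$$

*Proof.* Choose the nodes to maximize $\prod_{j<k}|\zeta_j-\zeta_k|^{a_ja_k}$. They are then distinct, and differentiating in $\theta_j$ gives
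$$\sum_{k\ne j}a_k\cot\frac{\theta_j-\theta_k}2=0 .$$
With $A=\sum_kA_k$, this says that $A-A_j$ vanishes at $\zeta_j$. Near $\zeta_j$, the rational function $A^2-\sum_kA_k^2$ differs from $2A_j(A-A_j)$ by a holomorphic function, so it has no pole there. It is bounded at infinity, and is therefore constant. Evaluating at $0$ gives
$$A^2-\sum_kA_k^2=\sigma^2 .$$
On $\mathbb T$ the function $A$ is purely imaginary, so $|\beta|^2=\sigma^2-A^2=|A+\sigma|^2$.

Since $\operatorname{Re}(A+\sigma)\ge\sigma>0$, we can write $A+\sigma=Q(z)/\prod_j(\zeta_j-z)$, where the polynomial $Q$ has no zero in $\overline{\mathbb D}$. As $\int_{\mathbb T}\log|\zeta_j-z|=0$, the mean value property gives the first formula.

The function $U_j=A_j/(A+\sigma)$ is holomorphic near $\overline{\mathbb D}$, and $U_j(\zeta_j)=1$. So $A_j(1-U_j)$ is also holomorphic near $\overline{\mathbb D}$. On $\mathbb T$,
$$\operatorname{Re}\big[A_j(1-U_j)\big]=\beta_j^2\operatorname{Re}\frac1{A+\sigma}=\sigma\frac{\beta_j^2}{|\beta|^2}.$$
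The mean value property gives the second formula. ∎

## 3. A sharp bound for Gaussian integrals

For $0<\rho<1$ and $\rho\le\kappa\le1$, define
$$N_\kappa(x)=\frac{1+\kappa}2\|x\|_K+\frac{1-\kappa}2\|-x\|_K,$$
$$I(\rho,\kappa)=\iint\exp\Big(-\tfrac12N_\kappa(x)^2-\psi(y)+\rho\,x\cdot y\Big)dx\,dy .$$
The integrand has Gaussian decay, because $N_\kappa\ge\frac{1+\rho}2\|\cdot\|_K$ and $\frac{1+\rho}2>\rho$. For $K=B$ the integral equals $(2\pi)^n(1-\rho^2)^{-n/2}$.

**Proposition 7.** *The inequality*
$$I(\rho,\kappa)\le\sqrt{P(K)}\,\frac{(2\pi)^n}{(1-\rho^2)^{n/2}}\tag{5}$$
*holds in each of the following cases:*

- *(a) $\kappa=1$, and $K$ or $K^\circ$ is centered;*
- *(b) $\kappa=\rho$;*
- *(c) $\rho\le\kappa\le1$, and $K^\circ$ is centered.*

*Proof.* We use Section 2 with
$$s=\frac{1-\rho^2}{1+\rho^2},\qquad r=\frac{2\rho}{1+\rho^2}.$$
Thus $r^2+s^2=1$, $r=(1+s)\rho$ and $(1+s)/s=2/(1-\rho^2)$. Scaling both variables by $\sqrt{1+s}$ gives $I(\rho,\kappa)=(1+s)^nJ$, where
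$$J=\int F(rx)\,e^{-(1+s)N_\kappa(x)^2/2}\,dx .$$
Let $X$ have density proportional to this integrand. Then $X$ is admissible, and
$$2\log J=2\,\mathbb E\log F(rX)-(1+s)\,\mathbb EN_\kappa(X)^2+2h(X).\tag{6}$$
Put $C=n\log\frac{2\pi}{1+s}+\log Z'$. Since $ZZ'=(\pi/s)^nP(K)$, inequality (5) is equivalent to
$$2\log J\le C+\log Z .\tag{7}$$

**(a)** The integral $I(\rho,1)$ is unchanged when $K$ and $K^\circ$ are exchanged, so we may assume that $K$ is centered. Take independent vectors $X_0=X,X_1,\dots,X_m$, where $X_1,\dots,X_m$ have density $e^{-2s\varphi}/Z$. This density is a mixture of uniform densities on dilates of $K$, so it has mean zero.

Take $a_0=r$ and $a_j=(1-r)/m$ for $j\ge1$, with the nodes of Lemma 6. Jensen's inequality, conditionally on $X$, gives
$$\mathbb E\log F\Big(\sum_ja_jX_j\Big)\ge\mathbb E\log F(rX).$$
Apply Lemma 5 with $H$ equal to the right side of (3). By Lemma 6,
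$$\begin{aligned}
2\,\mathbb E\log F(rX)&-2r\,\mathbb E\varphi(X)+w_0h(X)\\
&-2(1-r)\,\mathbb E\varphi(X_1)+(1-w_0)h(X_1)\le n\log\frac{2\pi}{1+\sigma}+\log Z'.
\end{aligned}$$
As $m\to\infty$, we have $\sigma\to s$ and $w_0\to1-\tau$, where $\tau=(1-r)/s$. Since $h(X_1)-2s\,\mathbb E\varphi(X_1)=\log Z$, we obtain
$$2\,\mathbb E\log F(rX)-2r\,\mathbb E\varphi(X)+(1-\tau)h(X)\le C-\tau\log Z .$$
By (2),
$$(1+\tau)\big(h(X)-2s\,\mathbb E\varphi(X)\big)\le(1+\tau)\log Z .$$
Add the last two inequalities. Since $r+s(1+\tau)=1+s$ and $N_1^2=2\varphi$, the left side of the sum is (6). This proves (7).

**(b)** Take $m=1$, $X_0=X$, $X_1=-X$, weights $a_0=\frac{1+r}2$, $a_1=\frac{1-r}2$, and nodes $\zeta_0=1$, $\zeta_1=-1$. Then $S_z=(\beta_0-\beta_1)X$, and
$$A_0-A_1=\frac{r+2z+rz^2}{1-z^2}=(1+s)\frac{(z+\rho)(1+\rho z)}{1-z^2}.$$
Hence $\int_{\mathbb T}h(S_z)=h(X)+n\log(1+s)$. Lemma 5 gives
$$2\,\mathbb E\log F(rX)-(1+r)\,\mathbb E\varphi(X)-(1-r)\,\mathbb E\varphi(-X)+h(X)\le C.\tag{8}$$
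Let $\chi(x)=\|x\|_K\|-x\|_K$. By Cauchy–Schwarz, $\int_{S^{n-1}}\chi^{-n/2}\le\int_{S^{n-1}}\|\cdot\|_K^{-n}$. In polar coordinates this says $\int e^{-s\chi}\le Z$. So (2) gives
$$h(X)-s\,\mathbb E\chi(X)\le\log Z .$$
Add this to (8) and use the identity
$$(1+r)\varphi(x)+(1-r)\varphi(-x)+s\chi(x)=(1+s)N_\rho(x)^2 .$$
The result is (7).

**(c)** By (a) and (b), it suffices to show that $I(\rho,\kappa)$ is convex in $\kappa$. Let $M(x)=\int e^{x\cdot y-\psi(y)}dy$. Polar coordinates give
$$I(\rho,\kappa)=\int_{S^{n-1}}\int_0^\infty e^{-t^2/2}t^{n-1}\,N_\kappa(u)^{-n}\,M\Big(\frac{\rho tu}{N_\kappa(u)}\Big)dt\,du .$$
The function $M$ is convex, and $\nabla M(0)=0$ because $K^\circ$ is centered. Thus $M$ is nondecreasing along rays from $0$. It follows that $N^{-n}$ and $M(\rho tu/N)$ are positive, nonincreasing, convex functions of $N>0$, so their product is convex. Finally, $N_\kappa(u)$ is affine in $\kappa$. ∎

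## 4. Proofs of Theorems 1 and 2

Volumes of balls are positive mixtures of the integrals just estimated.

**Lemma 8.** *For $0<\lambda<1$ and $\lambda\le\kappa\le1$,*
$$\omega_n\,\mu_K\{N_\kappa\le\lambda\}=\frac2{\pi\,n!}\int_0^{\pi/2}(\lambda\sin\theta)^n\,I(\lambda\sin\theta,\kappa)\,d\theta .$$

*Proof.* Use (1), and take polar coordinates with angular variables $u\in\{N_\kappa=1\}$ and $v\in\partial K^\circ$. Put $t=\lambda\,u\cdot v$, so that $t\le2\lambda/(1+\lambda)<1$. It suffices to show, for all $t<1$, that
$$\int_0^1\!\!\int_0^1\frac{(\alpha\gamma)^{n-1}d\alpha\,d\gamma}{(1-t\alpha\gamma)^{n+1}}
=\frac2{\pi\,n!}\int_0^{\pi/2}\!\!\sin^n\theta\int_0^\infty\!\!\!\int_0^\infty e^{-\frac{\alpha^2+\gamma^2}2+t\alpha\gamma\sin\theta}(\alpha\gamma)^{n-1}d\alpha\,d\gamma\,d\theta .$$
Both sides are holomorphic in $\operatorname{Re}t<1$, so we compare their $j$th derivatives at $0$. Put $k=n+j$. The left side gives $\Gamma(k)/(n!\,k)$. The right side gives
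$$\frac2{\pi\,n!}\cdot\frac{\sqrt\pi\,\Gamma(\frac{k+1}2)}{k\,\Gamma(\frac k2)}\cdot2^{k-2}\,\Gamma(\tfrac k2)^2 .$$
These agree by the duplication formula $\Gamma(\frac k2)\Gamma(\frac{k+1}2)=2^{1-k}\sqrt\pi\,\Gamma(k)$. ∎

**Proof of Theorem 1.** We have $\lambda K=\{N_1\le\lambda\}$. Apply Lemma 8 to $K$ and to $B$, and compare the integrands by Proposition 7(a). This proves the first inequality. The remaining assertions follow from the Blaschke–Santaló inequality with its equality case, and from linear invariance. ∎

**Proof of Theorem 2.** Translate so that $p=0$. Let $b$ be the centroid of $K^\circ$, and consider the projective map
$$T(x)=\frac{x}{1-b\cdot x}.$$
It fixes $0$, preserves Hilbert distances, and maps $K$ to a convex body with polar $K^\circ-b$. Its Jacobian is $(1-b\cdot x)^{-n-1}$, and
$$1-T(x)\cdot(y-b)=\frac{1-x\cdot y}{1-b\cdot x}.$$
By (1), it carries $\mu_K$ to $\mu_{TK}$. We may therefore assume that $K^\circ$ is centered.

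From the definition,
$$d_H(0,x)=\frac12\log\frac{1+\|-x\|_K}{1-\|x\|_K}.$$
So the Hilbert ball of radius $R$ is $\{N_\lambda\le\lambda\}$, where $\lambda=\tanh R$. Lemma 8 and Proposition 7(c), with $\kappa=\lambda$, give
$$\mu_K\{N_\lambda\le\lambda\}\le\sqrt{P(K)}\,\mu_B(\lambda B)=\sqrt{P(K)}\;n\omega_n\int_0^R\sinh^{n-1}t\,dt .$$
Now $P(K)\le1$, with equality only for an ellipsoid, and a convex body projectively equivalent to an ellipsoid is an ellipsoid. Conversely, for an ellipsoid the metric measure space is hyperbolic space, so equality holds. ∎

## 5. Proof of Theorem 3

Put $a=2\log\frac{1+\lambda}{1-\lambda}$. We must prove
$$\int_{\lambda K}|(K-x)^\circ|\,dx\ge\frac{a^n}{n!}.\tag{9}$$

### Step 1: a planar domain

Define a $2\pi$-periodic function by
$$v(\theta)=1-(1-\lambda)e^{a\theta/2\pi}\quad(0\le\theta\le\pi),\qquad v(\theta+\pi)=-v(\theta).$$
It is Lipschitz and has mean zero. It decreases from $\lambda$ to $-\lambda$ on $[0,\pi]$ and increases on $[-\pi,0]$. Label these two arcs $\varepsilon=+1$ and $\varepsilon=-1$ respectively. On the arc $\varepsilon$,
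$$\frac{d\theta}{2\pi}=\frac{|dv|}{a(1-\varepsilon v)}.\tag{10}$$

Let $f$ be the holomorphic function on $\mathbb D$ with $f(0)=0$ and $\operatorname{Re}f(e^{i\theta})=v(\theta)$. It is odd and continuous on $\overline{\mathbb D}$, and it extends analytically across the two open arcs. The images of these arcs are graphs $\{v+it_\pm(v)\}$ of real-analytic functions $t_\pm$ on $(-\lambda,\lambda)$.

We claim that $t_+>t_-$. Let $-\pi<\theta'<0<\theta<\pi$ with $v(\theta)=v(\theta')=v_0$. The conjugate function formula gives
$$t_+(v_0)-t_-(v_0)=\frac1{2\pi}\int_{\theta'}^{\theta'+2\pi}(v(\phi)-v_0)\Big[\cot\frac{\theta-\phi}2-\cot\frac{\theta'-\phi}2\Big]d\phi .$$
The bracket equals $\sin\frac{\theta'-\theta}2\big/\big(\sin\frac{\theta-\phi}2\sin\frac{\theta'-\phi}2\big)$. Both it and $v(\phi)-v_0$ are positive on $(\theta',\theta)$ and negative on $(\theta,\theta'+2\pi)$. This proves the claim.

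Thus $f$ is injective on $\mathbb T$. By the argument principle, it maps $\mathbb D$ conformally onto the Jordan domain
$$\Lambda=\{v+it:\ |v|<\lambda,\ t_-(v)<t<t_+(v)\}.$$

The curve $\partial\Lambda$ has area zero and avoids $0$. It also meets each line through $0$ in a countable set. Otherwise, by analyticity, one graph would lie in the line; by oddness so would the other, contradicting $t_+>t_-$. For $z\in\mathbb C^n$, the real-linear map $b\mapsto b\cdot z$ on $\mathbb R^n$ has image $\{0\}$, a line, or $\mathbb C$. Consequently
$$\{b\in\mathbb R^n:b\cdot z\in\partial\Lambda\}\text{ is a null set for every }z\in\mathbb C^n.\tag{11}$$

### Step 2: generic polytopes

By (1), the left side of (9) is continuous in $K$. So it suffices to treat
$$K=\{x:|b_j\cdot x|\le1,\ 1\le j\le m\}$$
for $m\ge n$ and almost every choice of $b_1,\dots,b_m\in\mathbb R^n$. We may assume that any $n$ of the $b_j$ are linearly independent.

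For an $n$-element set $I\subset\{1,\dots,m\}$, let $b_I$ be the matrix with rows $b_i$, $i\in I$. For $\zeta\in\overline{\mathbb D}{}^I$, let $z_I(\zeta)\in\mathbb C^n$ solve $b_i\cdot z=f(\zeta_i)$ for $i\in I$. Define the closed set
$$E_I=\{\zeta\in\overline{\mathbb D}{}^I:\ b_j\cdot z_I(\zeta)\in\overline\Lambda\text{ for all }j\notin I\}.$$
Let $p_I$ be the probability that a uniform point of $\mathbb T^I$ lies in $E_I$. By (11) and Fubini's theorem, we may also assume that replacing $\overline\Lambda$ by $\Lambda$ changes none of the $p_I$.

### Step 3: the inequality $\sum_Ip_I\ge1$

This is the "boundary feasibility" lemma of [OA]. We recall how it follows from a standard mass estimate:

> Let $\Omega\subset\mathbb C^n$ be open, and let $g:\Omega\to\mathbb C^m$ be holomorphic and vanish only at $0\in\Omega$, with $|g(z)|\asymp|z|^k$ near $0$. Suppose that $\{|g|\le c\}$ is compact for each $c<1$. Then
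> $$\int_{\{|g|<1\}}\sum_{|I|=n}\big|\det(\partial g_i/\partial z_l)_{i\in I,\,l\le n}\big|^2\ge\frac{(\pi k)^n}{n!}.$$

This estimate is a case of the monotonicity and comparison theorems for generalized Lelong numbers [De, Ch. III, §§5 and 7]. A direct proof by Stokes' theorem is given in [OA, §4].

Apply it to $\Omega=\{z:b_j\cdot z\in\Lambda\text{ for all }j\}$ and $g_j(z)=\big(f^{-1}(b_j\cdot z)\big)^k$. In the term indexed by $I$, change variables to
$$f^{-1}(b_i\cdot z)=u_i^{1/2k}\eta_i,\qquad 0<u_i<1,\quad\eta_i\in\mathbb T,\quad i\in I .$$
The measure becomes $(\pi k)^n\,du\,d\eta$, where $d\eta$ is the uniform probability on $\mathbb T^I$. The condition $|g|<1$ implies $\sum_iu_i<1$. Hence
$$\frac1{n!}\le\sum_I\int_{\{u_i>0,\ \sum u_i<1\}}\int_{\mathbb T^I}\mathbf 1_{E_I}\big((u_i^{1/2k}\eta_i)_{i\in I}\big)\,d\eta\,du .$$
Let $k\to\infty$. Since $E_I$ is closed, Fatou's lemma bounds the upper limit of the right side by $\sum_Ip_I/n!$.

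### Step 4: disjoint simplices in $(K-x)^\circ$

For $x\in\operatorname{int}(\lambda K)$, consider the possibly empty polytope
$$Q_x=\{y\in\mathbb R^n:\ t_-(b_j\cdot x)\le b_j\cdot y\le t_+(b_j\cdot x)\text{ for all }j\}.$$
For $\varepsilon\in\{\pm1\}^I$, call $(I,\varepsilon)$ *good at $x$* if the solution $y$ of
$$b_i\cdot y=t_{\varepsilon_i}(b_i\cdot x)\qquad(i\in I)$$
satisfies all the other inequalities strictly. Then $y$ is a vertex of $Q_x$ with exactly these active constraints, and its normal cone is spanned by the $\varepsilon_ib_i$. Distinct good pairs give distinct vertices, so their cones have disjoint interiors. Therefore the simplices
$$\Delta_{I,\varepsilon}(x)=\operatorname{conv}\Big(\{0\}\cup\Big\{\frac{\varepsilon_ib_i}{1-\varepsilon_ib_i\cdot x}:i\in I\Big\}\Big)$$
of the good pairs have disjoint interiors. They lie in $(K-x)^\circ$, because $\varepsilon_ib_i\cdot(x'-x)\le1-\varepsilon_ib_i\cdot x$ for $x'\in K$.

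Now compute $p_I$. On the product of arcs labelled by $\varepsilon$, use $x=\operatorname{Re}z_I(\zeta)$ as the coordinate. By (10), the uniform probability on $\mathbb T^I$ becomes
$$\frac{|\det b_I|\,dx}{a^n\prod_{i\in I}(1-\varepsilon_ib_i\cdot x)}=\frac{n!}{a^n}\,|\Delta_{I,\varepsilon}(x)|\,dx .$$
The condition $b_j\cdot z_I(\zeta)\in\Lambda$ for all $j\notin I$ says exactly that $x\in\operatorname{int}(\lambda K)$ and that $(I,\varepsilon)$ is good at $x$. Hence
$$1\le\sum_Ip_I=\frac{n!}{a^n}\int_{\lambda K}\sum_{(I,\varepsilon)\text{ good at }x}|\Delta_{I,\varepsilon}(x)|\,dx\le\frac{n!}{a^n}\int_{\lambda K}|(K-x)^\circ|\,dx .$$
This is (9). ∎

## 6. Proof of Theorem 4

Let $\nu$ and $\nu'$ be the cone probability measures on $\partial K$ and $\partial K^\circ$. Thus $dx=n|K|t^{n-1}dt\,d\nu(u)$ for $x=tu$, and similarly for $K^\circ$. Put
$$m_p(K)=\iint|u\cdot v|^p\,d\nu(u)\,d\nu'(v).$$
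The left side of the theorem equals $(\frac n{n+p})^2|K||K^\circ|\,m_p(K)$. So we must prove $m_p(K)\le m_p(B)/\sqrt{P(K)}$.

Let $f=\|\cdot\|_K^p\,\mathbf 1_K$, so that $\|f\|_2^2=n|K|/(n+2p)$. Let $\eta$ be the image of $f(x)\,dx\,d\nu'(v)$ under $(x,v)\mapsto x\cdot v$. Since $K=-K$, this is an even measure on $[-1,1]$. Its Fourier transform
$$E(t)=\int\hat f(tv)\,d\nu'(v)$$
is even and entire, and satisfies $|E(t)|\le\|f\|_1e^{|\operatorname{Im}t|}$. By Cauchy–Schwarz and polar coordinates,
$$\int_{\mathbb R^n}|E(|\xi|)|^2d\xi\le\frac{\omega_n}{|K^\circ|}\int_{\mathbb R^n}|\hat f|^2 .$$

The function $E(\sqrt{\xi\cdot\xi})$ is entire on $\mathbb C^n$, and $|\operatorname{Im}\sqrt{\xi\cdot\xi}|\le|\operatorname{Im}\xi|$. By the Paley–Wiener and Plancherel theorems, it is the Fourier transform of a real radial function $g$ supported in $B$, with
$$\|g\|_2^2\le\frac{\omega_n}{|K^\circ|}\|f\|_2^2 .$$
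The image of $g\,dx$ under $x\mapsto x_1$ has Fourier transform $E$, so it equals $\eta$. Therefore
$$m_p(K)\|f\|_2^2=\int|t|^p\,d\eta(t)=\int_Bg(x)|x_1|^p\,dx=m_p(B)\int_Bg(x)|x|^p\,dx .$$
By Cauchy–Schwarz, the last integral is at most
$$\|g\|_2\Big(\frac{n\omega_n}{n+2p}\Big)^{1/2}\le\frac{\|f\|_2^2}{\sqrt{P(K)}}.\qquad∎$$

## 7. Remarks

**Volume entropy.** The cotangent unit ball of the Hilbert metric at $x$ is half the difference body of $(K-x)^\circ$. By the Rogers–Shephard inequality, the Holmes–Thompson measure of $d_H$ is at most $2^{-n}\binom{2n}n\mu_K$, as observed in [Fa]. So Theorem 2 contains the entropy bound of [Th, VW].

**Theorem 2 does not come from a curvature bound.** For symmetric $K$, the Hilbert balls about $0$ are the sets $\lambda K$. Let $q(K)$ be the mean of $(x\cdot y)^2$ on $K\times K^\circ$. Expanding (1) gives
$$\frac{\mu_K(\lambda K)}{\mu_B(\lambda B)}=P(K)\Big(1+\binom{n+2}2\big(q(K)-q(B)\big)\lambda^2+O(\lambda^4)\Big).$$
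Klartag [Kl] found symmetric bodies in high dimension with $q(K)>q(B)$. For these bodies the ratio initially increases. Thus Bishop–Gromov monotonicity, and with it $\mathsf{CD}(-(n-1),n)$, fails for $(d_H,\mu_K)$, although Bishop's inequality holds.

**What is not proved here.** We do not classify the equality cases of Theorem 3. We do not prove the non-symmetric lower conjecture of [FVW], in which the simplex is extremal. We also do not know whether Theorem 2 holds with constant one for the Holmes–Thompson measure of $d_H$ itself.

## References

- [BBV] G. Berck, A. Bernig, C. Vernicos, *Volume entropy of Hilbert geometries*, Pacific J. Math. 245 (2010).
- [BK] G. Bianchi, M. Kelly, *A Fourier analytic proof of the Blaschke–Santaló inequality*, Proc. Amer. Math. Soc. 143 (2015).
- [BPS] K. J. Böröczky, K. Patsalos, C. Saroglou, *On Ball's conjectured Santaló type inequality*, arXiv:2602.20325.
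- [CW] T. Courtade, E. Wang, *Generalized Blaschke–Santaló-type inequalities, without symmetry restrictions*, preprint, 2025.
- [DCT] A. Dembo, T. Cover, J. Thomas, *Information theoretic inequalities*, IEEE Trans. Inform. Theory 37 (1991).
- [De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book, 2012.
- [Fa] D. Faifman, *A Funk perspective on billiards, projective geometry and Mahler volume*, arXiv:2012.12159.
- [Ft] M. Fathi, *A sharp symmetrized form of Talagrand's transport-entropy inequality for the Gaussian measure*, Electron. Commun. Probab. 23 (2018).
- [FVW] D. Faifman, C. Vernicos, C. Walsh, *Volume growth of Funk geometry and the flags of polytopes*, arXiv:2306.09268.
- [Gr] R. Gross, *A conformal Skorokhod embedding*, Electron. Commun. Probab. 24 (2019).
- [Kl] B. Klartag, *Isotropic constants and Mahler volumes*, Adv. Math. 330 (2018).
- [MP] M. Meyer, A. Pajor, *On the Blaschke–Santaló inequality*, Arch. Math. 55 (1990).
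- [OA] OpenAI, *The symmetric Mahler conjecture and its equality cases*, preprint, September 2026, github.com/openai/math.
- [Oh] S. Ohta, *Weighted Ricci curvature estimates for Hilbert and Funk geometries*, arXiv:1203.2001.
- [Th] N. Tholozan, *Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into PSL(3,ℝ)*, Duke Math. J. 166 (2017).
- [VW] C. Vernicos, C. Walsh, *Flag-approximability of convex bodies and volume growth of Hilbert geometries*, Ann. Sci. Éc. Norm. Supér. 54 (2021).
- [VY] C. Vernicos, D. Yang, *A centro-projective inequality*, C. R. Math. 357 (2019).
- [Wi] M. Winter, *A relation between Mahler volume and flag number for convex polytopes*, arXiv:2610.09990.
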